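# Minimum Vertex Cover in General Graphs: Beating Factor 2 with Near-Linear Information

Claude

*Autonomous unpublished manuscript*

## Abstract

We study minimum vertex cover when computation is free but the algorithm may learn only $\tilde O(n)$ bits about an arbitrary $n$-vertex graph. A maximal matching gives a $2$-approximation within this budget. No smaller constant is possible in one pass over an adversarial stream, or with one-way communication among many parties.

Our main result is a $(2-\delta)$-approximation, for an absolute constant $\delta>0$, using $\tilde O(n)$ adaptive queries of the form "does this set of vertex pairs contain an edge?" It gives the same ratio for any number of interacting parties who send $\tilde O(n)$ bits each. It also gives an $O(\log n)$-pass semi-streaming algorithm for random-order streams.

The method breaks two known $3/2$ barriers as well. We obtain ratio $3/2-\delta$ for mildly correlated stochastic graphs with $\tilde O(n/p)$ adaptive edge probes, and for two parties with $\tilde O(n)$ bits of two-way communication.

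## 1 Introduction

In the *minimum vertex cover* problem we seek a smallest set of vertices meeting every edge of a graph $G=(V,E)$. We consider settings where access to $E$ is the scarce resource: the edges must be queried, are spread among several parties, or arrive in a stream. The natural budget is $\tilde O(n)$ bits, since $\Omega(n)$ bits are needed for any constant ratio [DGR25]. Within this budget one can find a maximal matching, and hence a $2$-approximation.

Doing better in polynomial time is hard [KR08, OAI26], but this says nothing about the information required. Derakhshan, Durvasula and Haghtalab [DDH23] made use of the difference for *stochastic* vertex cover, where $G$ is a random subgraph of a known graph, and obtained ratio $3/2+\epsilon$. Their ideas led to a one-way protocol for $k$ parties with ratio $2-2^{1-k}+\epsilon$ on arbitrary graphs [DGR25]. This advantage over $2$ vanishes as $k$ grows. Assadi, Jiang and Xiang [AJX26] proved that it must vanish, and deduced that $2$ is optimal for single-pass semi-streaming algorithms. Their argument relies on information moving in only one direction, which leaves the basic question open.

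**Question 1.** *Do $\tilde O(n)$ adaptively chosen bits of information suffice to approximate vertex cover within a constant smaller than $2$ on every graph?*

We show that they do. An *OR query* names a set of vertex pairs and reveals whether any of them is an edge.

**Theorem 1.1.** *There is an absolute constant $\delta>0$ and an algorithm that makes $\tilde O(n)$ OR queries and returns a vertex cover that is $(2-\delta)$-approximate with probability $1-1/n$. Consequently, any number of parties who hold the edges of $G$ and share randomness can achieve this ratio by broadcasting $\tilde O(n)$ bits each.*

The highly adaptive part of the algorithm only needs to find edges in sets that contain many of them. This lets us run it on a randomly ordered stream.

**Theorem 1.2.** *There is an algorithm that uses $\tilde O(n)$ bits of memory and $O(\log n)$ passes over a uniformly random ordering of $E$, and returns a $(2-\delta)$-approximate vertex cover with probability at least $3/4$. The order is the same in every pass.*

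Finally, we return to the stochastic problem. For *mildly correlated* graphs, in which $O(n)$ edges may depend arbitrarily on the others, $3/2$ is the optimal non-adaptive ratio [DDH23]. It is also optimal for two-party one-way protocols with $\tilde O(n)$ bits [DGR25]. Adaptivity removes both barriers.

**Theorem 1.3.** *A $(3/2-\delta)$-approximate vertex cover can be found with probability $1-o(1)$*

1. *in a mildly correlated stochastic graph, with $\tilde O(n/p)$ adaptive probes of single edges, where $p$ is the smallest existence probability;*
2. *by two parties who share an arbitrary graph, with $\tilde O(n)$ bits of communication.*

The constant $\delta$ is very small, and we do not optimize it or the logarithmic factors. The running time is exponential. As in [AJX26], computation is not restricted, so streaming memory means the state kept between arrivals. We do not settle whether polylogarithmically many passes beat $2$ in *adversarial* order. Theorem 1.1 does show that an impossibility proof cannot come from a bound on per-party communication that allows unlimited rounds.

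**Independence and Adaptivity in Earlier Work.** Stochastic vertex cover was introduced in [BBD22]. For fully independent edges, ratio $1+\epsilon$ is now known with $O(n/(\epsilon^5p))$ non-adaptive probes [BGP+26]. With correlations, ratio $1+\epsilon$ is known only with a number of probes governed by the density of Ruzsa–Szemerédi graphs [DSX25]. On arbitrary *bipartite* graphs, $\tilde O(n)$ adaptive OR queries solve the problem exactly [BBE+22]. That result rests on the vertex cover linear program, whose integrality gap is $2$ on general graphs. We use it as a subroutine.

**Algorithm Design Overview.** After standard reductions, the hard case is a graph with a fractional perfect matching and an independent set $I$ containing almost half of the vertices. We keep a distribution $\mu$ over guesses for $I$. We do not try to identify $I$. We only want the intersection of a constant number of samples from $\mu$ to induce a graph with a small vertex cover.

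An edge that lies inside a $1/t$ fraction of the guesses teaches us only about $1/t$ bits. We can therefore afford to collect such edges only within a random $1/\mathrm{poly}(t)$ fraction of the vertices. This suffices, because such edges survive the intersection only if there are $\mathrm{poly}(t)$ of them per vertex.

There are, however, $\Theta(\log\log n)$ scales of $t$, and treating them separately gives only $2-o(1)$. We avoid this loss with nested vertex samples that share one load per vertex. We must also stop $\mu$ from overfitting the small samples. For this we show that guesses need very few degrees of freedom near vertices of high degree, and we let decisions there depend on those degrees of freedom alone.

Several ingredients are borrowed. Drawing a solution from a distribution and committing to it is the "hallucination" idea of [DDH23, DGR25]. Describing independent sets by few vertices is the idea behind graph containers [KW82]. Vertex sampling for matchings appears in [CLM+18]. Our linear-minus-quadratic potential comes from [BS15], and its use in random order follows [Ber20]. The rule for updating $\mu$ is follow-the-regularized-leader with a dilated entropy, as in [HGPS10].

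## 2 Notation

We write $\tau(G)$ and $\alpha(G)$ for the sizes of a minimum vertex cover and a maximum independent set, and $N(S)$ for the neighborhood of $S$. Let $\lambda=\lceil\log_2 n\rceil$. A *$\beta$-matching* is a subgraph of maximum degree at most $\beta$. The *double cover* of $G$ is the bipartite graph on $V\times\{0,1\}$ that joins $(u,0)$ to $(v,1)$ whenever $uv\in E$.

We use OR queries in three ways.

* **Search.** Binary search finds the first edge in any list of pairs with $O(\lambda)$ queries.
* **Estimation.** Give each pair a weight in $\{0\}\cup[n^{-2},n^2]$. The total weight of the edges can be estimated within a factor $1\pm1/\lambda$, with error probability $n^{-3}$, using $\mathrm{poly}(\lambda)$ queries. As in [Sto83], group the pairs by approximate weight. A group with $c$ edges, subsampled at rate $r$, contains no edge with probability $(1-r)^c$. Estimate this probability for $r=1/2,1/4,\dots$.
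* **Bipartite optimization.** A maximum matching in an $n$-vertex bipartite graph can be found with $\tilde O(n)$ OR queries [BBE+22]. An alternating search then gives a minimum vertex cover with $O(n\lambda)$ more. Bounded integer vertex weights are handled by cloning vertices.

**Observation 2.1.** *Give both copies of each $v$ in the double cover a weight $c(v)>0$. An independent set $I$ of $G$ yields a cover of weight $2c(V\setminus I)$. Conversely, given a cover of weight $c(V)-g$, the set $S$ of vertices with neither copy in the cover is independent and satisfies $c(S)-c(N(S))\ge g$.*

*Proof.* For the first part, take both copies of $V\setminus I$. For the second, the cover contains a copy of each vertex outside $S$ and both copies of each vertex of $N(S)$. ∎

## 3 Warm Up – From Crowns to Covers

Call an independent set $S$ a *crown* if $|N(S)|\le1.1|S|$. Sections 4 and 5 prove the following theorem.

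**Theorem 3.1.** *There is a constant $\epsilon>0$ such that the following holds for all large $n$. Suppose $\alpha(G)\ge(1/2-\epsilon)n$, and we know a permutation $\pi$ of $V$ with $\{v,\pi(v)\}\in E$ for all but $\epsilon n$ vertices $v$. Then $\tilde O(n)$ OR queries suffice to find a crown of size at least $\epsilon n$ with probability at least $0.8-o(1)$. The query bound holds on every input.*

We first show how to use it.

**Lemma 3.2.** *With $\tilde O(n)$ OR queries one can find a set $P$ and an induced subgraph $H$ such that $P$ covers every edge outside $H$ and $|P|\le1.1(\tau(G)-\tau(H))$. With probability $1-1/n$, either $H$ has no vertices or $\alpha(H)<(1/2-\epsilon)|V(H)|$.*

*Proof.* Start with $H=G$ and $P=\emptyset$, and repeat two steps.

First, compute a minimum cover of the double cover of $H$. Move to $P$ the vertices with both copies in it, and delete the vertices with neither copy in it. By the Nemhauser–Trotter theorem [NT75], $\tau(H)$ falls by exactly the number of vertices moved, and the double cover of the new $H$ has a perfect matching. This matching gives a permutation $\pi$ with $\{v,\pi(v)\}\in E$ for all $v\in V(H)$.

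Second, run Theorem 3.1 on $H$ independently $O(\lambda)$ times, checking each output with $O(n)$ queries. If no crown of size $\epsilon|V(H)|$ is found, stop. Otherwise move its neighborhood $N(S)$ to $P$ and delete $S$. The edges $\{v,\pi(v)\}$ with $v\in S$ form a matching inside $S\cup N(S)$, so $\tau(H)$ falls by at least $|S|$.

There are $O(\lambda/\epsilon)$ iterations. If $H$ reaches constant size, we solve it exactly. ∎

**Proof of Theorem 1.1.** Return $P\cup V(H)$. Since $|V(H)|\le\tau(H)/(1/2+\epsilon)$, its size is at most $(2-\epsilon)\tau(G)$. The parties answer each query by broadcasting one bit each. ∎

## 4 The Algorithm for Finding a Crown

Let $K$ be a sufficiently large integer constant, and set $\epsilon=1/(12K^4)$ and $\zeta=50/K$. Define
$$t_j=\lambda^{10\cdot2^j},\qquad \rho_0=1,\qquad \rho_j=t_j^{-4}\quad(j\ge1).$$
Thus $t_{j+1}=t_j^2$. Let $L=O(\log\log n)$ be the largest $j$ with $t_j^{20}\le2n$. We call $0,\dots,L$ the *levels*.

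A *hypothesis* is a vector $z\in\{\pm1\}^V$. It *violates* the pair $uv$ if $z(u)=z(v)=1$.

### 4.1 Building the hypotheses

The first phase ties each vertex to a nearby representative. Near vertices of high degree, there are few representatives.

> **Algorithm 1.** Building the hypotheses.
>
> 1. Each vertex has a *tail* and a *head*, both initially active. For $i=\lambda,\lambda-1,\dots,0$:
>    * Set $\omega(v,u)=2^{-i}$ whenever the tail of $v$ and the head of $u$ are active.
>    * Estimate $\mathrm{out}(v)=\sum_{u\in N(v)}\omega(v,u)$ and $\mathrm{in}(v)=\sum_{u\in N(v)}\omega(u,v)$ for all $v$.
>    * Deactivate each active tail $v$ whose estimated $\mathrm{out}(v)$ is at least $1$, and set $s(v)=2^i$. Deactivate each head whose estimated $\mathrm{in}(v)$ is at least $K$.
> 2. Set $s(v)=1$ for the tails still active. Let $\sigma(v)$ be the largest $j\ge1$ with $t_j^{20}\le s(v)$, or $0$ if there is none.
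> 3. For $j=L,\dots,0$, first let every unanchored $v$ with $\sigma(v)=j$ be its own *anchor*. Then, while some $v$ with $\sigma(v)=j$ anchors fewer than $K$ other vertices and has an unanchored neighbor, make $v$ the anchor of that neighbor.
> 4. Let $D$ consist of the vertices that have an inactive head or anchor $K$ other vertices.
> 5. Define edge weights $f$, initially zero. For each ordered adjacent pair $(v,u)$, add $\omega(v,u)/\mathrm{out}(v)$ to $f(uv)$ if $\sigma(v)\ge1$, and add $1$ if $v$ anchors $u$. Estimate each $f$-degree $d(v)$ by a nonnegative multiple $\tilde d(v)$ of $K^{-2}$, with error at most $K^{-2}$.
> 6. With weights $c(v)=12K^2-\tilde d(v)$, find a cover of the double cover whose weight is within $n/K^2$ of the minimum. If its weight is below $c(V)-n/K^2$, return the set $S$ of Observation 2.1.
> 7. Draw independent exponential variables $\xi_u$ of mean $1$. If $\sigma(v)\ge1$, the *parent* of $v$ is the neighbor $u$ minimizing $\xi_u/\omega(v,u)$. Otherwise $v$ is its own parent.
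> 8. For $\chi\in\{\pm1\}^V$, let $z_\chi(u)=(-1)^{h(u)}\chi(\mathrm{parent}(\mathrm{anchor}(u)))$. Here $h(u)\le2$ counts the edges used in walking from $u$ to its anchor and on to the anchor's parent. Let $Z$ consist of those $z_\chi$ for which $z_\chi(v)=z_\chi(\pi(v))$ holds for at most $3\zeta n$ vertices $v$.

By Section 2, this takes $\tilde O(n)$ queries. Put $G'=G-D$ and $W_j=\{u:\sigma(\mathrm{anchor}(u))\ge j\}$, so that $V=W_0\supseteq\dots\supseteq W_L$. For a pair $e=uv$, let $\sigma^+(e)$ and $\sigma^-(e)$ be the larger and the smaller of $\sigma(u)$ and $\sigma(v)$.

**Lemma 4.1.** *Under the assumptions of Theorem 3.1, with probability at least $0.9-o(1)$, Algorithm 1 either returns a crown of size at least $\epsilon n$ or guarantees the following.*

* **(H1)** *We have $|D|\le\zeta n$. Each edge $e$ of $G'$ lies inside $W_{\sigma^+(e)}$, and each $v$ has degree at most $4t_{\sigma(v)}^{40}$ in $G'$.*
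* **(H2)** *For $j\ge1$, the members of $Z$ have at most $2^{\lambda^2n/t_j^{20}}$ distinct restrictions to $W_j$.*
* **(H3)** *There are $z^\star\in Z$ and a set $C$ of at most $\zeta n$ vertices that meets every edge violated by $z^\star$.*

*Proof.* All estimates are accurate with probability $1-o(1)$, and we assume that they are. Weights at most double in a round, so $\mathrm{out}(v)\le4$ and $\mathrm{in}(v)\le4K$ throughout. An inactive tail has $\mathrm{out}(v)\ge1/2$, and an inactive head has $\mathrm{in}(v)\ge K/2$.

*(H1).* At most $8n/K$ heads are inactive, and at most $n/K$ vertices anchor $K$ others. Every neighbor $u\notin D$ of $v$ has $\omega(v,u)=1/s(v)$, so there are at most $4s(v)<4t_{\sigma(v)}^{40}$ of them. If $v\notin D$, then $v$ and all its neighbors are anchored by the end of round $\sigma(v)$ of Step 3.

*(H2).* If $\sigma(v)\ge1$, the minimum in Step 7 is exponential with rate $\mathrm{out}(v)\ge1/2$. With probability $1-1/n$, all these minima are at most $4\lambda$. In that case, the parent $u$ of a vertex with $\sigma(v)\ge j$ has $\xi_u\le4\lambda/t_j^{20}$. By Markov's inequality, at most $\lambda^2n/t_j^{20}$ vertices have such a small $\xi_u$, except with probability $4/\lambda$ for each level. The values of $\chi$ on these vertices determine $z_\chi$ on $W_j$.

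*The crown.* We have $d(v)\le1+8K+K+1\le11K$, so $12K^2(1-1/K)\le c(v)\le12K^2$. A set returned in Step 6 has $c(S)-c(N(S))>n/K^2$. Hence $|S|\ge\epsilon n$ and $|N(S)|\le1.1|S|$.

*(H3).* Suppose Step 6 does not return. Let $I$ be a maximum independent set, let $J=V\setminus I$, and let $f(J)$ be the weight of the edges inside $J$. Since $d(J)-d(I)=2f(J)$, Observation 2.1 gives
$$\frac{2n}{K^2}\ \ge\ c(I)-c(J)\ \ge\ -24K^2\epsilon n+2f(J)-\frac n{K^2}.$$
Thus $f(J)\le2.5n/K^2$.

Let $\chi$ be $1$ on $I$ and $-1$ on $J$. Put $z^\star=z_\chi$ and $C=\{u:z^\star(u)\ne\chi(u)\}$. Then $C$ meets every edge violated by $z^\star$. A vertex lies in $C$ only if its walk in Step 8 uses an edge inside $J$. A vertex $v$ with $\sigma(v)\geq 1$ picks parent $u$ with probability $\omega(v,u)/\mathrm{out}(v)$, and it anchors at most $K+1$ vertices. Therefore $\mathbb E|C|\le(K+1)f(J)\le5n/K$, and $|C|\le\zeta n$ with probability at least $0.9$.

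Finally, $\chi(v)=\chi(\pi(v))=1$ for at most $\epsilon n$ vertices. Consequently $\chi(v)=\chi(\pi(v))=-1$ for at most $n-2|I|+\epsilon n\le3\epsilon n$ vertices. Since $4\epsilon n+2|C|\le3\zeta n$, we have $z^\star\in Z$. ∎

### 4.2 Learning a distribution

Call a function on $Z$ *$j$-measurable* if it depends only on the restriction of $z$ to $W_j$. Such a function is also $i$-measurable for all $i\le j$.

Level $j$ holds a vertex sample $R_j$, where $V=R_0\supseteq\dots\supseteq R_L$. It also holds a function $x_e^j:Z\to\mathbb R_{\ge0}$ for each pair $e\subseteq R_j$. The *load* of a vertex is $\ell_v^j=\sum_{e\ni v}x_e^j$. Higher levels see only a *published* copy $\hat\ell_v^j$ of this load. Define the following functions on $Z$:
$$B_v^j=\sum_{i<j}\hat\ell_v^i,\qquad \Lambda_v^j=B_v^j+\ell_v^j,\qquad \Phi_j=\sum_{v\in R_j}\ell_v^j\,(3-2B_v^j-\ell_v^j),$$
$$\mathrm{Test}=\sum_{j=0}^L\frac1{\rho_j}\Big(\Phi_j+\sum_{v\in R_j}\ell_v^j\Big).$$

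To *reset* level $j\ge1$, set $x^j$ and $\hat\ell^j$ to zero, and draw a new $R_j$ by keeping each vertex of $R_{j-1}$ independently with probability $\rho_j/\rho_{j-1}$.

Let $\mu$ be a distribution on $Z$. Consider a pair $e=uv\subseteq(R_j\cap W_{\sigma^+(e)})\setminus D$ with $\sigma^-(e)\ge j$. Let $g_e^j(z)$ be the expectation of $\Lambda_u^j+\Lambda_v^j$ under $\mu$, conditioned on agreeing with $z$ on $W_{\sigma^+(e)}$. It is undefined if this condition has probability zero. Put
$$A_e^j=\{z\in Z:\ z\text{ violates }e,\ g_e^j(z)\text{ is defined, and }g_e^j(z)\le1\}.$$
We call $e$ a *candidate* at level $j$ if $\mu(A_e^j)\ge1/t_j$. The algorithm knows which pairs are candidates without making queries.

> **Algorithm 2.** Learning a distribution.
>
> Initially all $z\in Z$ are alive, all loads and the function $\mathrm{Loss}:Z\to\mathbb R$ are zero, and levels $1,\dots,L$ are reset in this order. Repeat:
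>
> 1. Kill every $z$ with $\mathrm{Test}(z)>17\zeta n$.
> 2. Among distributions on the live hypotheses, let $\mu$ minimize $\mathbb E_\mu[\mathrm{Loss}]-\sum_jt_j^3\,\mathsf H_j(\mu)$. Here $\mathsf H_j(\mu)$ is the entropy, in nats, of the restriction of $z\sim\mu$ to $W_j$.
> 3. Make one *move*.
>    * If some level has $\mathbb E_\mu\Phi_j\le-\rho_jn/t_j$, *shrink* it by multiplying $x^j$ by $1-1/(\rho_jn)$.
>    * Otherwise the algorithm is in a *waiting state*. Find an edge $e$ that is a candidate at some level $j$, and *insert* it by adding the indicator of $A_e^j$ to $x_e^j$. If there is no such edge, return $\mu$.
> 4. Add to $\mathrm{Loss}$ the change that this move caused in $\Phi_j$, multiplied by $t_j$.
> 5. If level $j$ has made $\lceil\rho_jn/\lambda^3\rceil$ moves since it was last reset or published, *publish* it: set $\hat\ell^j=\ell^j$ and reset levels $j+1,\dots,L$ in this order.
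>
> Abort if no hypothesis is alive, or after $13t_0^3n$ moves.

Each move needs at most one search, so Algorithm 2 makes $\tilde O(n)$ queries.

## 5 The Analysis

The following lemma says that 42 independent samples from $\mu$ have few violated edges in common. Its second pair of parameters is needed only in Section 6.

**Lemma 5.1.** *Assume (H1)–(H3), and let $(\beta,\Gamma)$ be $(1,0)$ or $(t_0^5,\,t_0^4n)$. With probability $1-o(1)$, Algorithm 2 does not abort, and every waiting state with at most $\Gamma$ candidate edges has the following property. For independent $z_1,\dots,z_{42}\sim\mu$, consider the edges of $G'$ violated by all of them. There is a vertex set of expected size at most $3000\zeta n$ whose removal leaves these edges with maximum degree less than $\beta$.*

*This holds for any rule for choosing among candidate edges that does not see future samples.*

We prove the lemma in Section 5.1, and first use it to find the crown.

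**Proof of Theorem 3.1.** Run Algorithm 1 and, unless it returns a crown, Algorithm 2. Draw $q=\lfloor K^{1/84}\rfloor$ independent hypotheses $z_1,\dots,z_q$ from $\mu$, and put
$$S_0=\Big\{v:\sum_rz_r(v)\ge42\Big\}.$$
Each vertex of $S_0$ is positive in at least $(q+42)/2$ of the samples, so every edge inside $S_0$ is violated by at least 42 of them. Let $X$ be the union of the sets given by Lemma 5.1, over all 42-element subsets of the samples. Then $\mathbb E|X|\le3000q^{42}\zeta n=O(n/\sqrt K)$, and $G'[S_0\setminus X]$ has maximum degree at most $q^{42}(\beta-1)$.

A sum of $q$ independent and identically distributed signs, of any bias, has absolute value below 42 with probability $O(1/\sqrt q)$. By the definition of $Z$, at most $3q\zeta n$ vertices have $z_r(v)=z_r(\pi(v))$ for some $r$. For every $v$ outside these two exceptional classes, $v$ or $\pi(v)$ lies in $S_0$. The constants in these bounds do not depend on $K$. So for large $K$, Markov's inequality gives, with probability at least $0.9$,
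$$|S_0\setminus D|-2|X|\ge0.49n.\tag{1}$$

Now take $\beta=1$, so that $X$ covers all edges inside $S_0\setminus D$. Find a maximal matching in this set and delete its at most $2|X|$ vertices. The remaining set $S$ is independent and has size at least $0.49n$. It is a crown because $|N(S)|\le0.51n$. ∎

### 5.1 Proof of Lemma 5.1

We begin with three properties of the state.

**Claim 5.2.**

1. *The function $x_e^j$ is $\sigma^+(e)$-measurable, and vanishes on hypotheses that do not violate $e$. Hence all loads at $v$ are $\sigma(v)$-measurable, and $\Phi_j$ is $j$-measurable.*
2. *We always have $\Lambda_v^j\le2(L+1)^2$.*
3. *As long as $|R_j|\le2\rho_jn$, a move at level $j$ changes $\Phi_j(z)$ by at most $\lambda$, and $\sum_v|\ell_v^j(z)-\hat\ell_v^j(z)|\le\rho_jn/\lambda^2$, for every $z$.*

*Proof.* The set $A_e^j$ is $\sigma^+(e)$-measurable, and only vertices with $\sigma(v)\ge j$ receive load at level $j$. This gives the first part.

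For the second, fix $v$ and $a$, and consider the sum of $x_e^j$ over $e\ni v$ with $\sigma^+(e)=a$. This sum is $a$-measurable and at most $\Lambda_v^j$, so it is at most $g_e^j$ for each such $e$. An insertion therefore increases it only where it is at most $1$, and it never exceeds $2$. There are at most $(L+1)^2$ choices of a level and a value of $a$.

By the second part, a move changes $\Phi_j(z)$ and the total load by $\mathrm{poly}(L)\le\lambda$. Fewer than $\rho_jn/\lambda^3$ moves are unpublished at any time. ∎

**A reference matching.** We next define some functions of a sequence $z_1,z_2,\dots\in Z$. They depend on the output of Algorithm 1, but not on the run of Algorithm 2.

Fix an order of the edges of $G'$ in which $\sigma^+$ is non-increasing. Let $M$ be the greedy $\beta$-matching, in this order, among the edges violated by all of $z_1,\dots,z_{42}$. Removing the at most $2|M|/\beta$ vertices of degree $\beta$ in $M$ leaves these edges with maximum degree less than $\beta$. So it suffices to prove
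$$\mathbb E|M|/\beta\le1500\zeta n.\tag{2}$$

We divide $M$ among the levels. Put $T_j=t_j^2$ and $\theta_j=t_j^{-41}$. Let $\mathrm{Sym}_j$ be the operator that averages a function over all permutations of $z_1,\dots,z_{T_j}$. Set $U_e^0=\mathbf 1[e\in M]/\beta$, and for $0\le j\le\sigma^-(e)$ define
$$Q_e^j=\mathrm{Sym}_jU_e^j,\qquad Y_e^j=U_e^j\cdot\mathbf 1[Q_e^j\ge\theta_j],\qquad U_e^{j+1}=U_e^j-Y_e^j.$$
For $j>\sigma^-(e)$, put $Y_e^j=0$. By construction $\mathrm{Sym}_jU_e^{j+1}\le\theta_j$, and therefore
$$Q_e^j\le\theta_{j-1}\qquad(j\ge1).\tag{3}$$

Let $\bar y_e^j$ be the average of $Y_e^j$ over all permutations of $z_2,\dots,z_{T_j}$. Set $y_e^0=\bar y_e^0$, and for $j\ge1$ set $y_e^j=\bar y_e^j\cdot\mathbf 1[\bar y_e^j\le t_j^{-6}]$. Finally, let $w_v^j=\sum_{e\ni v}y_e^j$.

Since $\sum_j\sum_{e\ni v}Y_e^j\le1$, we have $w_v^j\le1$. For an i.i.d. sequence, the same inequality gives
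$$\mathbb E\Big[\sum_jw_v^j\ \Big|\ z_1\Big]\le1.\tag{4}$$
By (H1) and the greedy order, $Y_e^j$ and $y_e^j$ depend only on the restrictions of $z_1,\dots,z_{T_j}$ to $W_{\sigma^+(e)}$. They vanish unless $\sigma^-(e)\ge j$. Thus all level-$j$ quantities are determined by $T_j$ restrictions to $W_j$, which permits a union bound.

**Claim 5.3.** *With probability $1-o(1)$, the following hold at all times, for all sequences $z_1,z_2,\dots\in Z$ and all $i<j$:*
$$\sum_eY_e^j\ \le\ \frac1{\rho_j^2}\sum_{e\subseteq R_j}Y_e^j+\frac n\lambda,\tag{5}$$
$$\frac1{\rho_j}\sum_{v\in R_j}\Big|\frac1{\rho_j}\sum_{u\in R_j}y_{uv}^j-w_v^j\Big|\ \le\ \frac n\lambda,\tag{6}$$
$$\Big|\frac1{\rho_j}\sum_{v\in R_j}F(v)-\frac1{\rho_i}\sum_{v\in R_i}F(v)\Big|\ \le\ \frac n\lambda.\tag{7}$$
*In (7), $F(v)$ is any one of $1$, $\mathbf 1_C(v)$, $\hat\ell_v^i(z_1)\,w_v^j$ and $\psi_v(B_v^{i+1}(z^\star))$, where $\psi_v(x)=8\cdot\mathbf 1_C(v)\,x-x^2$.*

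*Proof.* For each level $h\ge1$, draw in advance a list of $n^2$ independent subsets of $V$ at rate $\rho_h/\rho_{h-1}$. A reset intersects $R_{h-1}$ with the next set on the list.

Condition on the history just before some reset of level $i+1$. Until the next such reset, $R_i$ and $\hat\ell^0,\dots,\hat\ell^i$ do not change. During this period, $R_j$ is the intersection of $R_i$ with one previously unused set from each of the lists $i+1,\dots,j$. There are at most $n^{2L}$ such intersections, and each is a random subset of $R_i$ at rate $\rho_j/\rho_i$. Fix one of them, and fix the sequence of hypotheses.

Each function $F$ is now fixed and bounded in absolute value by $\lambda$. By Hoeffding's inequality, (7) fails with probability at most $2\exp(-2n\rho_j^2/\lambda^4)$.

For (5) and (6), take $i=0$. The sampled sum in (5) has expectation $\sum_eY_e^j$. In (6), the inner sampled sum has mean $w_v^j$ and variance at most $t_j^{-6}/\rho_j=t_j^{-2}$, so the left side has expectation at most $n/t_j$. Adding or removing one vertex of $R_j$ changes either expression by at most $2/\rho_j^2$. By McDiarmid's inequality, each bound fails with probability at most $\exp(-n\rho_j^4/(8\lambda^2))$.

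All these failure probabilities are at most $\exp(-n/t_j^{17})$. Each event depends on the sequence only through the restrictions of $z_1,\dots,z_{T_j}$ to $W_j$. For the third choice of $F$, this uses Claim 5.2 and the fact that $w_v^j=0$ unless $\sigma(v)\ge j$. By (H2), there are at most $\exp(\lambda^2n/t_j^{18})$ choices of these restrictions. There are $n^{O(L)}$ choices of levels, period and intersection. Since $t_j\ge\lambda^{10}$ and $n/t_j^{17}\ge t_j^3/2$, the union bound is $o(1)$. ∎

From now on we assume the conclusion of Claim 5.3. In particular, $|R_j|\le2\rho_jn$. Note that (5) and (6) also hold trivially for $j=0$. An error of size $\mathrm{poly}(L)\,n/\lambda$ is $o(n)$.

**Claim 5.4.** *The hypothesis $z^\star$ is never killed.*

*Proof.* Evaluate all functions at $z^\star$. Every edge with $x_e^j>0$ meets $C$, so $\sum_v\ell_v^j\le2\sum_{v\in C}\ell_v^j$. It follows that
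$$\mathrm{Test}\le\sum_j\frac1{\rho_j}\sum_{v\in R_j}\big(\psi_v(B_v^j+\ell_v^j)-\psi_v(B_v^j)\big).$$
By Claim 5.2, replacing $B_v^j+\ell_v^j$ with $B_v^{j+1}=B_v^j+\hat\ell_v^j$ changes the right side by $o(n)$. By (7), applied to consecutive levels, the resulting sum telescopes up to $o(n)$. Since $B_v^0=0$ and $\psi_v\le16\cdot\mathbf 1_C(v)$, we get
$$\mathrm{Test}\le\frac1{\rho_L}\sum_{v\in R_L}\psi_v(B_v^{L+1})+o(n)\le16|C|+o(n)<17\zeta n.\qquad∎$$

**Claim 5.5.** *The algorithm makes at most $12t_0^3n$ moves.*

*Proof.* We follow the minimum value of the objective in Step 2. By (H2), it starts above $-2t_0^3n$. By Claim 5.4, it never exceeds $\mathrm{Loss}(z^\star)$. Killing hypotheses cannot lower it.

Let $\Delta$ be the change in $\Phi_j$ caused by a move. For an insertion of $e=uv$, we have $\Delta=\mathbf 1_{A_e^j}\cdot(4-2\Lambda_u^j-2\Lambda_v^j)$. Conditioning on the restriction to $W_{\sigma^+(e)}$ gives $\mathbb E_\mu\Delta\ge2\mu(A_e^j)$. For a shrink by the factor $1-s$, where $s=1/(\rho_jn)$, we have
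$$\Delta=-s\Phi_j+(s-s^2)\sum_v(\ell_v^j)^2\ge-s\Phi_j.$$
In both cases $\mathbb E_\mu[t_j\Delta]\ge1$.

Let $\mu'$ be another distribution on the live hypotheses, and let $r$ be the $\ell_1$ distance between the marginals of $\mu$ and $\mu'$ on $W_j$. Negative entropy is $1$-strongly convex in the $\ell_1$ norm. So before the move, the objective at $\mu'$ exceeds its minimum by at least $t_j^3r^2/2$. The function $\Delta$ is $j$-measurable and bounded by $\lambda$, so $\mathbb E_{\mu'}[t_j\Delta]\ge1-t_j\lambda r$. The move therefore raises the minimum by at least
$$\min_r\big(1-t_j\lambda r+t_j^3r^2/2\big)=1-\frac{\lambda^2}{2t_j}\ge\frac12.$$

It remains to bound $\mathrm{Loss}(z^\star)$ after $m$ moves. Between two resets of level $j$, its changes to $\Phi_j$ add up to the latest value of $\Phi_j$, which is at most $3|R_j|\le6\rho_jn$. Level $0$ is never reset. Level $j\ge1$ is reset at most $1+m\lambda^3/(\rho_{j-1}n)$ times. Since $t_j\rho_j/\rho_{j-1}\le1/t_j$,
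$$\mathrm{Loss}(z^\star)\le7t_0n+6\lambda^3m\sum_{j\ge1}\frac1{t_j}\le7t_0n+\frac m4.$$
Hence $m/2\le2t_0^3n+7t_0n+m/4$, which proves the claim. ∎

So the algorithm does not abort. Fix a waiting state with at most $\Gamma$ candidate edges, and let $z_1,z_2,\dots$ be independent samples from its distribution $\mu$. No level can be shrunk, so $\sum_j\mathbb E_\mu\Phi_j/\rho_j\ge-o(n)$. Every live hypothesis passes the test. Together these facts give
$$\sum_j\frac1{\rho_j}\sum_{v\in R_j}\mathbb E_\mu\ell_v^j\le17\zeta n+o(n).\tag{8}$$
We will charge $M$ to these loads.

**Claim 5.6.** *If an edge $e=uv\subseteq R_j$ of $G'$ is not a candidate at level $j$, then*
$$\mathbb E\,Y_e^j\le84\,\mathbb E\big[y_e^j\,(\Lambda_u^j(z_1)+\Lambda_v^j(z_1))\big]+\exp(-t_j/3).$$

*Proof.* We may assume $j\le\sigma^-(e)$, so that $\mu(A_e^j)<1/t_j$. Write $T=T_j$. By a Chernoff bound, at most $2T/t_j$ of $z_1,\dots,z_T$ lie in $A_e^j$, except with probability $\exp(-t_j/3)$. Fix such a sequence. If $Q_e^j<\theta_j$, then $\mathrm{Sym}_jY_e^j=0$. Assume instead that $Q_e^j\ge\theta_j$, so that $\mathrm{Sym}_jY_e^j=Q_e^j$.

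Let $\bar y_r$ be the value of $\bar y_e^j$ when $z_r$ is moved to the first position. The average of the $\bar y_r$ is $Q_e^j$. Call an index $r$ *bad* if $z_r\in A_e^j$, or if $j\ge1$ and $\bar y_r>t_j^{-6}$. By (3), the second condition holds for at most a $\theta_{j-1}t_j^6\le1/t_j$ fraction of the indices.

Under a random permutation, the first 42 indices are all bad with probability at most $(3/t_j)^{42}\le\theta_j/2\le Q_e^j/2$. The function $Y_e^j$ is at most $1$ and symmetric in its first 42 arguments. A union bound over the position of an index that is not bad now gives
$$\frac{Q_e^j}2\le\frac{42}T\sum_{r\text{ not bad}}\bar y_r.$$

If $\bar y_r>0$, then $z_r$ violates $e$. If $r$ is also not bad, then $g_e^j(z_r)>1$, and $\bar y_r$ survives the truncation that defines $y_e^j$. Hence $\mathrm{Sym}_jY_e^j\le84\,\mathrm{Sym}_j\big[y_e^j\,g_e^j(z_1)\big]$.

Now take expectations. The function $y_e^j$ depends on $z_1$ only through its restriction to $W_{\sigma^+(e)}$. We may therefore replace the conditional expectation $g_e^j(z_1)$ by $\Lambda_u^j(z_1)+\Lambda_v^j(z_1)$. ∎

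Two parts of $M$ are negligible. The first is the part assigned to no level. By (H1), at most $4nt_j^{40}$ edges have $\sigma^-(e)=j$, and each has $\mathbb EU_e^{j+1}\le\theta_j$. Their total contribution is at most $\sum_j4n/t_j=o(n)$.

The second is the contribution of candidate edges to $\rho_j^{-2}\sum_{e\subseteq R_j}\mathbb EY_e^j$. It is at most $\Gamma/\beta\le n/t_0$ for $j=0$. By (3), it is at most $\Gamma\rho_j^{-2}\theta_{j-1}\le n/t_j$ for $j\ge1$.

Evaluating all loads at $z_1$, we conclude that
$$
\begin{aligned}
\frac{\mathbb E|M|}{\beta}
&\le\sum_j\frac1{\rho_j^2}\sum_{e\subseteq R_j}\mathbb EY_e^j+o(n)&&\text{by (5)}\\
&\le84\sum_j\frac1{\rho_j}\sum_{v\in R_j}\mathbb E\big[w_v^j\Lambda_v^j\big]+o(n)&&\text{by Claim 5.6 and (6)}\\
&\le84\sum_{i\le j}\frac1{\rho_j}\sum_{v\in R_j}\mathbb E\big[w_v^j\hat\ell_v^i\big]+o(n)&&\text{by Claim 5.2}\\
&\le84\sum_i\frac1{\rho_i}\sum_{v\in R_i}\mathbb E\Big[\hat\ell_v^i\sum_{j\ge i}w_v^j\Big]+o(n)&&\text{by (7)}\\
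&\le84\sum_i\frac1{\rho_i}\sum_{v\in R_i}\mathbb E_\mu\ell_v^i+o(n)&&\text{by (4) and Claim 5.2.}
\end{aligned}
$$
By (8), this is at most $1428\zeta n+o(n)$. This proves (2), and with it Lemma 5.1. ∎

## 6 Working with Random-Order Streams

We need a streaming routine for bipartite graphs. For any constant $\gamma>0$, the multiplicative-weights algorithm of Assadi [Ass24] uses $O(\lambda)$ passes and $\tilde O(n)$ memory. With high probability it yields a matching $M$ and a vertex cover of size at most $(1+\gamma)|M|$.

We recall how the cover arises. Put $\gamma'=\gamma/2$ and run $T=4\lambda/\gamma'$ rounds. In each round, sample $O(n/\gamma')$ edges in proportion to their weights, compute a minimum cover of the sample, and double the weights of the edges it misses. A union bound over vertex sets shows that it misses at most a $\gamma'/4$ fraction of the weight. So no edge is missed more than $\gamma'T$ times. The average of the covers, divided by $1-\gamma'$, is a fractional cover, and threshold rounding makes it integral at no cost. By König's theorem, some sample contains a matching at least as large as the average cover.

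**Lemma 6.1.** *Let $H$ be an induced subgraph of $G$ on $n'\ge\sqrt n$ vertices that satisfies the assumptions of Theorem 3.1. Both $H$ and $\pi$ may depend on the order of the stream. In $O(\lambda)$ passes and $\tilde O(n)$ memory, one can find an independent set of $H$ of size at least $\epsilon n'$, with failure probability at most $0.2+o(1)$.*

*Proof.* Define all parameters in terms of $n'$. Steps 1, 3, 5 and 7 of Algorithm 1 take $O(\lambda)$ passes, with exact counters in place of estimates. Step 6 uses the routine above with $\gamma=\epsilon/10$. If it returns a crown, we are done.

Run Algorithm 2 during one pass. In each waiting state, insert the next candidate edge to arrive. The state is determined by the list of moves and the samples. By the bound on resets in Claim 5.5, these take $\tilde O(n)$ bits.

We claim that some waiting state has at most $\Gamma=t_0^4n'$ candidate edges. Generate the order from independent uniform arrival times in $[0,1]$, fix the coins used for the samples, and let $m=13t_0^3n'+1$. The input to Algorithm 2, including $V(H)$, has a description of $O(n'\lambda)$ bits. Together with the list of insertions, it determines the candidate edge sets $F_1,F_2,\dots$ of the at most $m$ waiting states. So there are $2^{O(m\lambda)}$ possible sequences of these sets.

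The waiting periods partition $[0,1]$, and no edge of $F_i$ arrives in the interior of the $i$th period. Shrink each period to an open interval $I_i$ whose endpoints are multiples of $1/(4m)$. These intervals are disjoint, have total length at least $1/2$, and can be chosen in $2^{O(m\lambda)}$ ways. For fixed sets and intervals with all $|F_i|>\Gamma$, the probability that each $F_i$ avoids $I_i$ is
$$\prod_e\Big(1-\sum_{i:\,e\in F_i}|I_i|\Big)\le\exp(-\Gamma/2).$$
Since $m\lambda=o(\Gamma)$, a union bound proves the claim. One more pass counts the candidate edges of every waiting state and identifies a suitable one.

Apply Lemma 5.1 to that state with $\beta=t_0^5$, and form $S_0$ as in the proof of Theorem 3.1. In one pass, compute a maximal $\lambda\beta$-matching inside $S_0\setminus D$. It has at most $\lambda\beta|X|+q^{42}\beta n'$ edges, so at most $2|X|+o(n')$ vertices reach degree $\lambda\beta$. Delete them. By (1), the remaining set $S$ has at least $0.48n'$ vertices. By maximality, all edges inside $S$ are stored.

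Let $I$ be a maximum independent set of $H$. If $|I\cap S|\ge0.1n'$, a maximum independent set of the stored graph $H[S]$ is large enough. Otherwise $V(H)\setminus S$ contains at least $0.39n'$ vertices of $I$ and at most $0.13n'$ other vertices. A maximal matching there leaves at least $0.26n'$ vertices unmatched, and these are independent. We compute both sets and return the larger. ∎

**Proof of Theorem 1.2.** Let $\gamma=\epsilon/10$ and $\tau=\tau(G)$. Apply the bipartite routine to the double cover of $G$. Let $V_i$ be the set of vertices with exactly $i$ copies in the resulting cover, and put $H=G[V_1]$ and $n'=|V_1|$. Then $V_2$ covers all edges outside $H$, and
$$2|V_2|+n'\le2(1+\gamma)\tau.$$

If $|V_2|+n'\le(2-\epsilon/2)\tau$, the cover $V_1\cup V_2$ suffices. Otherwise $|V_2|\le\epsilon\tau$ and $n'\ge(2-2\epsilon)\tau$. In that case $\alpha(H)\ge n'-\tau\ge(1/2-\epsilon)n'$.

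Any cover of the double cover of $H$ extends to one for $G$ by adding both copies of $V_2$. By König's theorem, the double cover of $H$ therefore has a matching of size at least
$$\frac{2|V_2|+n'}{1+\gamma}-2|V_2|\ge(1-2\gamma)n'.$$
A second call to the routine finds one of size at least $(1-3\gamma)n'$, and we extend it to a permutation $\pi$.

Lemma 6.1 now gives an independent set $S$ of size at least $\epsilon n'$. If $n'<\sqrt n$, we instead store $H$ and solve it exactly. The cover $(V_1\cup V_2)\setminus S$ has size at most $(1-\epsilon)(2|V_2|+n')\le(2-\epsilon)\tau$. The algorithm attempts all these steps within its memory bound, verifies its covers in a last pass, and returns the smallest. ∎

## 7 Beating 3/2 Under Mild Correlation

In the stochastic problem, $G$ is a random subgraph of a known base graph, and a *probe* reveals whether one base edge is present. The process is *mildly correlated* if the base edges split into sets $E_1$ and $E_2$ such that the edges of $E_1$ are mutually independent, each is present with probability at least $p$, and $|E_2|=O(n)$. The edges of $E_2$ may depend arbitrarily on $E_1$, and the algorithm does not know the split. This includes the model of [DDH23].

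We first show that probes can simulate OR queries.

**Lemma 7.1.** *In a mildly correlated graph, $Q$ adaptive OR queries can be answered with $O((Q+n)/p)$ probes, with probability at least $1-e^{-n}$.*

*Proof.* If a queried set contains an edge already known to be present, answer yes. Otherwise probe its unprobed base edges until one is present or none remain. At most $Q$ probes succeed in total.

Fix the coins of the algorithm, and run it with a fixed assignment to $E_2$. Each probe of $E_1$ then succeeds with conditional probability at least $p$. By a Chernoff bound, the run makes more than $8(Q+|E_2|+n)/p$ such probes with probability at most $\exp(-|E_2|-n)$. Take a union bound over the $2^{|E_2|}$ assignments. ∎

The next lemma is a form of the hallucination step of [DDH23, DGR25].

**Lemma 7.2.** *Let $\mathcal A$ be a known family of subsets of a set of size $n'\le n$. One can draw $O(\lambda)$ members of $\mathcal A$ with the following guarantee. For every fixed $I\in\mathcal A$ of size $an'$, with probability $1-1/n$ some drawn set $A$ has $|A\cap I|\ge(a^2-\epsilon/4)n'$.*

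*Proof.* Try every multiple $a'$ of $\epsilon/16$ in $[0,1]$, and consider the one with $a-\epsilon/16<a'\le a$. Let $x$ be the point of minimum Euclidean norm in the convex hull of the indicator vectors of the members of size at least $a'n'$. Then
$$\langle x,\mathbf 1_I\rangle\ge\|x\|_2^2\ge a'^2n'\ge(a^2-\epsilon/8)n'.$$
A random member with mean $x$ therefore has the required intersection with probability at least $\epsilon/8$. Draw $O(\lambda/\epsilon)$ members for each $a'$. ∎

**Proof of Theorem 1.3.** Apply Lemma 3.2, using Lemma 7.1 in the stochastic case. If $H$ has no vertices, we are done. Otherwise let $n'=|V(H)|$, and let $I$ be a maximum independent set of $H$. It has size $an'$ with $a<1/2-\epsilon$.

In the stochastic case, let $\mathcal A$ consist of the subsets of $V(H)$ that span at most $n\lambda/p$ base edges. Except with probability $2^n(1-p)^{n/p}=o(1)$, every independent set of $G$ spans at most $|E_2|+n/p$ base edges. So $I\in\mathcal A$. Probe all base edges inside the sets drawn in Lemma 7.2.

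In the two-party case, let $\mathcal A$ consist of the subsets of $V(H)$ that span none of the first party's edges. The first party sends the drawn sets to the second.

In both cases the graph induced by each drawn set is now known. We thus find an independent set $S$ of $H$ of size at least $(a^2-\epsilon/4)n'$. Since $\tau(H)=(1-a)n'\ge n'/2$,
$$|V(H)\setminus S|\le(1+a+\epsilon/2)\,\tau(H)\le(3/2-\epsilon/2)\,\tau(H).$$
Together with $|P|\le1.1(\tau(G)-\tau(H))$, this shows that $P\cup(V(H)\setminus S)$ is $(3/2-\epsilon/2)$-approximate. All three main theorems hold with $\delta=\epsilon/2$. ∎
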